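\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Bounded densities and maximal Lyapunov exponents]{Bounded densities, maximal Lyapunov exponents and rigidity of partially hyperbolic dynamics on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unstable foliation of a conservative partially hyperbolic diffeomorphism of any closed $3$-manifold has the uniform bounded density property if and only if the unstable Lyapunov exponent equals the growth rate of unstable curves. We then classify, up to smooth conjugacy, the diffeomorphisms whose two strong foliations have this property. On the $3$-torus this proves a conjecture of Micena and Tahzibi when the linearization is hyperbolic, and gives its correct form otherwise.
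\end{abstract}

\maketitle

\section{Introduction}

This paper is about the constraints that the disintegration of volume along invariant foliations places on a partially hyperbolic diffeomorphism. Micena and Tahzibi \cite{MT} introduced a uniform version of absolute continuity, the uniform bounded density property. They proved that on $\T^3$ it forces the Lyapunov exponents to be those of the linearization, and they conjectured that it forces a $C^1$ conjugacy. We extend their theorem to all closed $3$-manifolds, prove its converse, and find the diffeomorphisms that satisfy its hypothesis.

Throughout, $M$ is a closed connected $3$-manifold, $m$ is a smooth volume of total mass one, and $f:M\to M$ is a $C^2$ diffeomorphism which is \emph{conservative}, that is, preserves $m$. We also assume that $f$ is \emph{partially hyperbolic}: there is a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles such that, for some Riemannian metric, the functions $J^\sigma f=\|Df|E^\sigma\|$ satisfy
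$$J^sf<\min\{1,J^cf\}\le\max\{1,J^cf\}<J^uf .$$
This pointwise condition is weaker than the absolute one used in \cite{MT}. The foliations tangent to $E^s$ and $E^u$ are denoted by $\F^s$ and $\F^u$, and $\F^\sigma_r(x)$ is the arc of radius $r$ about $x$ in its leaf. We put $E^{cu}=E^c\oplus E^u$ and write $|I|$ for the length of a curve $I$.

\subsection{Regularity of foliations}

A \emph{foliated box} of a one-dimensional foliation is an embedded copy of $D^2\times[0,1]$ whose vertical segments, the \emph{plaques}, lie in leaves. The plaques may be arbitrarily long.

\begin{definition}[\cite{MT}]
A one-dimensional foliation has the \emph{uniform bounded density} (U.B.D.) property if there is $K>1$ such that, in every foliated box, the conditional probability of $m$ on almost every plaque has density between $K^{-1}$ and $K$ with respect to normalized arc length.
\end{definition}

We compare this property with the integrated Lyapunov exponents $\Lambda^\sigma(f)=\int\log J^\sigma f\,dm$. On a general manifold there is no linearization, and its role is played by the growth of curves \cite{HSX}. Let
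$$L_n=\sup\{|f^nI| : I\text{ is an unstable arc of length }1\}.$$
Since $L_{n+k}\le2L_nL_k$, we can define
$$\chi^u(f)=\lim_{n\to\infty}\tfrac1n\log L_n,\qquad \chi^s(f)=\chi^u(f^{-1}).$$
The number $\chi^u(f)$ is the unstable topological entropy, and it is at most $h_{\rm top}(f)$ \cite{HHW}. One always has $\Lambda^u\le\chi^u$ and $\Lambda^s\ge-\chi^s$; see \cite{SX}, or apply Jensen's inequality to \eqref{ZL} below. On $\T^3$ the \emph{linearization} of $f$ is the automorphism $A$ homotopic to it, and $\chi^u(f)$ and $-\chi^s(f)$ are its exponents $\lambda^u(A)$ and $\lambda^s(A)$ (Proposition \ref{solv}).

\section{Statement of Results and Questions}

Our first result treats one foliation at a time. It assumes neither ergodicity nor dynamical coherence.

\begin{theorem}\label{A}
Let $f$ be a $C^2$ conservative partially hyperbolic diffeomorphism of a closed $3$-manifold. The following are equivalent:
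\begin{enumerate}
\item[(a)] $\F^u$ has the U.B.D. property;
\item[(b)] $\Lambda^u(f)=\chi^u(f)$;
\item[(c)] there is $C>1$ such that $C^{-1}\le e^{-n\chi^u(f)}J^uf^n(x)\le C$ for all $x\in M$ and $n\in\Z$.
\end{enumerate}
\end{theorem}

The statement for $\F^s$ follows by considering $f^{-1}$. The main theorem of \cite{MT} is the implication (a)$\Rightarrow$(b) on $\T^3$. Gomes and Santiago \cite{GS} relate bounded densities to periodic data when $\F^u$ is minimal.

For the converse, the closest work is that of Buzzi, Shi, F.~Yang and J.~Yang \cite{BSYY}. They assume \emph{homogeneous growth}, meaning that $|f^nI|$ is uniformly comparable to $e^{n\chi^u}$ for all unit unstable arcs $I$. They then show that $\log J^uf$ is measurably cohomologous to a constant when a Gibbs state has maximal unstable entropy. They verify homogeneous growth for several classes, including derived from Anosov maps, maps of $3$-nilmanifolds, and perturbations of time-one maps of geodesic flows. Theorem \ref{A} needs no such assumption. We replace it by the inequality $L_n\le C\int J^uf^n\,dm$, which we prove in general and show to be sufficient.

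When both foliations have the U.B.D. property, we obtain a smooth classification.

\begin{theorem}\label{B}
Let $f$ be a $C^\infty$ conservative partially hyperbolic diffeomorphism of a closed $3$-manifold. The following are equivalent:
\begin{enumerate}
\item[(a)] $\F^s$ and $\F^u$ have the U.B.D. property;
\item[(b)] $\Lambda^u(f)=\chi^u(f)$ and $\Lambda^s(f)=-\chi^s(f)$;
\item[(c)] a lift of an iterate of $f$ to a finite cover is $C^\infty$ conjugate to one of the following:
\begin{enumerate}
\item[(i)] a hyperbolic automorphism of $\T^3$;
\item[(ii)] a diffeomorphism of a principal circle bundle over $\T^2$ that commutes with the circle action and covers a hyperbolic automorphism;
\item[(iii)] the time-$t$ map, $t\ne0$, of an algebraic Anosov flow.
\end{enumerate}
\end{enumerate}
\end{theorem}

Up to finite covers, the algebraic Anosov flows are the constant-time suspensions of hyperbolic automorphisms of $\T^2$ and the diagonal flows on compact quotients of $\wt{SL}(2,\R)$.

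Rigidity under (b) was known near particular models. For Anosov maps of $\T^3$ see Saghin--Yang \cite{SY} and Micena--Tahzibi \cite{MT2}. Small perturbations of skew products are treated in \cite{SY}, and small perturbations of time-one maps of geodesic flows in \cite{BSYY}. Carrasco, Pujals and F.~Rodriguez Hertz \cite{CPR} obtained a list of this kind assuming smooth invariant bundles and constant rates; see also \cite{LXZ} for rigidity from the regularity of the bundles. For Anosov flows, entropy rigidity is due to De Simoi, Leguil, Vinhage and Y.~Yang \cite{DLVY}, and we use their theorem. Theorem \ref{B} has the following consequence of the same type.

\begin{corollary}
Let $f$ be as in Theorem \ref{B}. If $m$ has maximal entropy and the center exponent vanishes almost everywhere, then (c) holds with a model of type (ii) or (iii).
\end{corollary}

Indeed, Pesin's formula gives $\Lambda^u=-\Lambda^s=h_{\rm top}(f)\ge\max\{\chi^u,\chi^s\}$, so (b) holds.

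On the torus we need neither covers nor iterates, and $C^2$ regularity suffices.

\begin{theorem}\label{C}
Let $f$ be a $C^2$ conservative partially hyperbolic diffeomorphism of $\T^3$ with linearization $A$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\F^s$ and $\F^u$ have the U.B.D. property;
\item[(b)] $\Lambda^u(f)=\lambda^u(A)$ and $\Lambda^s(f)=\lambda^s(A)$;
\item[(c)] either $A$ is hyperbolic and $f$ is $C^1$ conjugate to $A$, or $A$ is not hyperbolic and $f$ is $C^1$ conjugate to a map
$$(z,t)\mapsto(Bz,\pm t+\tau(z))$$
of $\T^2\times\T$, where $B$ is a hyperbolic automorphism.
\end{enumerate}
If $f$ is $C^\infty$, the conjugacy can be taken $C^\infty$.
\end{theorem}

The conjecture of \cite{MT} is that (a) implies $C^1$ conjugacy to $A$. It is therefore true when $A$ is hyperbolic. Var\~ao \cite{V} proved the corresponding statement with the U.B.D. property imposed on the center foliation.

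\begin{remark}
The second alternative in (c) cannot be reduced to the linear map. Let $f(z,t)=(Bz,t+\tau(z))$, where $\tau:\T^2\to\R$ is smooth and has an irrational sum over some periodic orbit of $B$. An iterate of $f$ rotates a circle irrationally. No iterate of $A=B\times{\rm id}$ does so, since such a circle would lie in a torus $\T^2\times\{t\}$, where $A$ is expansive.

Both foliations are needed in Theorem \ref{C}, even for Anosov maps. A small conservative perturbation of $A$ that moves points inside the center-stable planes still satisfies Theorem \ref{A}(c), and it can change $\Lambda^s$ \cite{BB}.
\end{remark}

We leave open whether one foliation suffices on other manifolds.

\begin{question}
Suppose that $f$ is $C^\infty$, that $\pi_1(M)$ is not virtually solvable, and that $\F^u$ has the U.B.D. property. Must $\F^s$ have it too?
\end{question}

Theorem \ref{A} characterizes the global maxima of $\Lambda^u$ in each homotopy class on $\T^3$. The problem posed in \cite{MT} concerns local maxima, so the following also remains.

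\begin{question}
Is every local maximum of $\Lambda^u$ on $\T^3$ a global maximum in its homotopy class?
\end{question}

\section{Preliminaries}

We write $J_n=J^uf^n$. The letters $c,C$ denote positive constants that do not depend on points or on $n$, and $a\asymp b$ means $cb\le a\le Cb$. For $n\ge0$ we have $J_n\asymp\|Df^n\|$. So condition (c) of Theorem \ref{A} says that $\|Df^n\|\asymp e^{n\chi}$ for $n\ge0$ and some $\chi$, necessarily equal to $\chi^u$. In particular it is invariant under $C^1$ conjugacy.

\subsection{Densities along unstable leaves}

The foliations $\F^s$ and $\F^u$ are absolutely continuous, and their local holonomies have bounded Jacobians \cite{BP}. The conditional density of $m$ on the unstable plaque of $x$ is proportional to
$$\Delta^u(x,y)=\prod_{i\ge1}\frac{J^uf(f^{-i}x)}{J^uf(f^{-i}y)}=\lim_{n\to\infty}\frac{J_{-n}(y)}{J_{-n}(x)},$$
see \cite{PS,L}. On pairs at bounded leaf distance, $\Delta^u$ is continuous and $\Delta^u\asymp1$. Moreover,
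\begin{equation}\label{cocycle}
\Delta^u(f^nx,f^ny)=\Delta^u(x,y)\,J_n(x)/J_n(y),\qquad n\in\Z .
\end{equation}
Covering $M$ by finitely many foliated boxes, we get
\begin{equation}\label{ZL}
Z_n:=\int J_n\,dm\le CL_n,\qquad n\ge0.
\end{equation}

\begin{lemma}[cf. \cite{MT}]\label{ubd}
$\F^u$ has the U.B.D. property if and only if $J_n(x)\asymp J_n(y)$ for all $n\in\Z$ and all $x,y$ in a common unstable leaf.
\end{lemma}

\begin{proof}
By \eqref{cocycle} and the definition of $\Delta^u$, the second condition says that $\Delta^u\asymp1$ on entire leaves. This clearly implies the U.B.D. property. Conversely, the U.B.D. property gives $K^{-2}\le\Delta^u\le K^2$ on almost every plaque of each box, and hence on every plaque by continuity. Every compact unstable arc lies in a plaque of some box.
\end{proof}

It follows that each condition of Theorem \ref{A} is unaffected by passing to an iterate or to a finite cover. Unless stated otherwise, we assume that each $E^\sigma$ is oriented by a unit vector field $e^\sigma$ and that $Df$ preserves these orientations.

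Let $\Gamma_x:\R\to\F^u(x)$ be the inverse of $y\mapsto\int_x^y\Delta^u(x,z)\,dz$. These are the usual affine parametrizations. They satisfy $\Gamma_x(0)=x$, $\Gamma_x'(0)=e^u(x)$ and
\begin{equation}\label{affine}
f^n(\Gamma_x(t))=\Gamma_{f^nx}(J_n(x)t).
\end{equation}
They depend continuously on $x$ in the $C^1$ topology on compact sets, and in the $C^\infty$ topology when $f$ is $C^\infty$.

\subsection{Partially hyperbolic diffeomorphisms on 3-manifolds}

The map $f$ is \emph{accessible} if any two points are joined by a path made of stable and unstable arcs.

\begin{theorem}[Fenley--Potrie \cite{FP1,FP2}]\label{FP}
If $\pi_1(M)$ is not virtually solvable, then $f$ is accessible.
\end{theorem}

The paper \cite{FP2} is a recent preprint, and we use it only through this statement. For accessible maps, and for virtually solvable fundamental groups, our proofs rely on published results alone.

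\begin{theorem}[Burns--Wilkinson \cite{BW}, Wilkinson \cite{W}]\label{W}
Suppose that $f$ is accessible.
\begin{enumerate}
\item $f$ is ergodic, and any two points are joined by a bounded number of stable and unstable arcs of bounded length.
\item If $\varphi$ is H\"older and $\varphi=u-u\circ f$ almost everywhere for a measurable $u$, then this equation has a continuous solution.
\item If $f$ and $\varphi$ are $C^\infty$ and $Df|E^c$ preserves a continuous norm, then every continuous solution is $C^\infty$.
\end{enumerate}
\end{theorem}

The center bunching needed in (1) and (2) is automatic because $\dim E^c=1$. The hypothesis of (3) gives strong $r$-bunching for every $r$.

A conservative map has no torus tangent to $E^s\oplus E^c$ or $E^{cu}$, so the classification of Hammerlindl and Potrie applies to it.

\begin{theorem}[\cite{H1,HP1,HP2,H2}]\label{HP}
Suppose that $\pi_1(M)$ is virtually solvable. After passing to a finite cover and an iterate, $f$ has invariant foliations $\F^{cs},\F^{cu},\F^c$, and a leaf conjugacy carries them to those of one of the following models: an automorphism of $\T^3$, an automorphism of a Heisenberg nilmanifold, or the time-one map of the suspension of a hyperbolic automorphism of $\T^2$.

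On $\T^3$ no cover or iterate is needed, and the model is the linearization. In the suspension case, either $f$ is accessible or there is an embedded $C^1$ torus tangent to $E^s\oplus E^u$.
\end{theorem}

Thus, after passing to a finite cover and an iterate, we are in one of three cases:
\begin{enumerate}
\item[(N)] $f$ is leaf conjugate to an automorphism of $\T^3$ or of a Heisenberg nilmanifold;
\item[(S)] $f$ is leaf conjugate to the time-one map of a suspension, and there is a torus $T$ tangent to $E^s\oplus E^u$;
\item[(A)] $f$ is accessible and $\pi_1(M)$ is not virtually nilpotent.
\end{enumerate}

In the models, the space of center leaves in the universal cover is $\R^2$. In cases (N) and (S), the leaf conjugacy therefore gives a continuous surjection
$$P=(H^s,H^u):\wt M\to\R^2$$
whose fibers are the center leaves. The function $H^u$ is constant on center-stable leaves and strictly monotone on unstable leaves, and symmetrically for $H^s$. If $g$ is a deck transformation or a lift $\tilde f$ of $f$, then $P\circ g=\bar g\circ P$, where $\bar g$ is affine with diagonal linear part. More precisely:
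\begin{itemize}
\item In case (N), deck transformations act by translations. For a suitable origin, $\bar f={\rm diag}(a_s,a_u)$, where $a_s,a_u$ are the stable and unstable eigenvalues of the model.
\item In case (S), $\bar f={\rm id}$ for a suitable lift. A deck transformation $\gamma$ has linear part ${\rm diag}(b^{-k(\gamma)},b^{k(\gamma)})$, where $b>1$ and $k$ generates $H^1(M;\Z)\cong\Z$.
\end{itemize}
On $\T^3$ the functions $H^\sigma$ orient the bundles, so $f^2$ satisfies our orientation convention.

\subsection{Regularity along foliations}\label{reg}

We use three standard facts. First, a continuous map with continuous derivatives along the leaves of $\F^s$, $\F^c$ and $\F^u$ is $C^1$. Second, Journ\'e's theorem \cite{J}: given two transverse continuous foliations with uniformly $C^\infty$ leaves, a map that is uniformly $C^\infty$ along both is $C^\infty$, with uniform bounds. Third, if $Df|E^c$ preserves a continuous norm, then the invariant foliations $\F^{cs},\F^{cu},\F^c$ exist \cite[\S7]{HHU}. If in addition $f$ is $C^\infty$, it is $r$-normally hyperbolic for all $r$, so their leaves are uniformly $C^\infty$ \cite{HPS}.

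\section{Technical Rigidity Results and proof of Theorem \ref{A}}

In this section $\chi=\chi^u(f)$. Three propositions deal with case (A). The first gives a linear isoperimetric inequality for surfaces tangent to $E^{cu}$, and is proved in the appendix.

\begin{proposition}\label{form}
If $\pi_1(M)$ is not virtually nilpotent, there is a smooth $1$-form $\beta$ with $d\beta(e^c,e^u)>0$ everywhere.
\end{proposition}

From it we deduce that no unstable arc grows much faster than an average one.

\begin{proposition}\label{mean}
If $\pi_1(M)$ is not virtually nilpotent, then $L_n\le CZ_n$ for all $n\ge0$.
\end{proposition}

\begin{proposition}\label{cob}
Suppose that $f$ is ergodic, that $L_n\le CZ_n$ for all $n\ge0$, and that $\Lambda^u(f)=\chi$. Then $\log J^uf-\chi=u-u\circ f$ almost everywhere, for some measurable function $u$.
\end{proposition}

The last proposition covers the other two cases.

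\begin{proposition}\label{solv}
In cases (N) and (S) the following hold.
\begin{enumerate}
\item $|f^nI|\asymp e^{n\chi}$ for all unit unstable arcs $I$ and $n\ge0$. In case (N), $\chi=\log|a_u|$.
\item If $\Lambda^u(f)=\chi$, then $J_n\asymp e^{n\chi}$, each function $H^u\circ\Gamma_x$ is affine, and $H^u$ is a $C^1$ submersion.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem \ref{A}}

Condition (c) implies (b) directly, and implies (a) by Lemma \ref{ubd}. Note that it is enough to prove (c) for $n\ge0$.

Assume (a). In cases (N) and (S), Lemma \ref{ubd} and Proposition \ref{solv}(1) give $J_n(x)\asymp|f^nI|\asymp e^{n\chi}$, where $I$ is a unit unstable arc through $x$. In case (A), the relation $J_n(x)\asymp J_n(y)$, $n\ge0$, holds along unstable leaves by Lemma \ref{ubd}. It holds along stable arcs of bounded length because $J^uf$ is H\"older. By Theorem \ref{W}(1) it holds for all $x,y\in M$. Taking logarithms and integrating in $y$ gives $J_n\asymp e^{n\Lambda^u}$, which is (c).

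Assume (b). In cases (N) and (S), condition (c) is part of Proposition \ref{solv}(2). In case (A), Propositions \ref{mean} and \ref{cob} and Theorem \ref{W} give
\begin{equation}\label{cont}
\log J^uf-\chi=u-u\circ f\quad\text{with $u$ continuous},
\end{equation}
and (c) follows. \qed

\subsection{Proof of Proposition \ref{mean}}

We use two known facts. The local unstable arcs through a short curve tangent to $E^c$ form a $C^1$ surface tangent to $E^{cu}$ \cite{BBI}. Also, unstable leaves in $\wt M$ do not return close to themselves \cite{BI}: for small $\varepsilon>0$, two points of a lifted unstable leaf at leaf distance at least $1$ are more than $4\varepsilon$ apart.

By the first fact there is a small $r>0$ with the following property. Each $x$ lies in a $C^1$ disc $D$ tangent to $E^{cu}$ which, in normal coordinates at $x$, is a graph of small slope over the disc of radius $2r$ in $E^{cu}(x)$. For $t\in[r,2r]$, the part $D_t$ over the disc of radius $t$ contains $I=\F^u_{r/2}(x)$.

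Lift to $\wt M$ and put $\Sigma=\tilde f^n(D_t)$. This disc is tangent to $E^{cu}$, so Proposition \ref{form} and Stokes' theorem give
\begin{equation}\label{iso}
{\rm area}(\Sigma)\le C\int_\Sigma d\beta\le C|\partial\Sigma| .
\end{equation}
Choose $N\ge|f^nI|$ points $z_i$ on $\tilde f^nI$, with consecutive points at leaf distance $1$. The balls $B(z_i,2\varepsilon)$ are disjoint.

Suppose that $\partial\Sigma$ misses $B(z_i,\varepsilon)$. Since $E^{cu}$ is almost constant on this ball, $\Sigma\cap B(z_i,\varepsilon)$ contains a graph over a disc of radius $\varepsilon/4$. Its area is then at least $c\varepsilon^2$.

Suppose instead that $\partial\Sigma$ meets $B(z_i,\varepsilon)$. Then either $\partial\Sigma\cap B(z_i,2\varepsilon)$ has length at least $\varepsilon$, or $\partial\Sigma\subset B(z_i,2\varepsilon)$. The latter happens for at most one $i$.

Summing over $i$ and using \eqref{iso}, we obtain
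$$|f^nI|\le N\le C\bigl(1+|f^n(\partial D_t)|\bigr).$$
Average over $t\in[r,2r]$. Since $\|Df^n\|\le CJ_n$ and $J_n\ge1$, this gives
$$|f^nI|\le C\int_DJ_n\,d{\rm area}.$$

Finally, thicken $D$ by stable arcs of a fixed small radius. Along each of these arcs $J_n$ varies by a bounded factor. By absolute continuity, the arcs through a Borel set $E\subset D$ fill a set of volume at least $c\,{\rm area}(E)$. Hence $\int_DJ_n\,d{\rm area}\le CZ_n$. All constants are independent of $x$, and a unit unstable arc is covered by a bounded number of arcs such as $I$. \qed

\subsection{Proof of Proposition \ref{cob}}

We use a Poincar\'e series, as in the Patterson--Sullivan construction of conformal measures. By \eqref{ZL}, the sum $Q_\theta=\sum_{n\ge0}e^{-n\theta}Z_n$ is finite for $\theta>\chi$. Put
$$F_\theta=\frac1{Q_\theta}\sum_{n\ge0}e^{-n\theta}J_n,\qquad w_\theta(x)=\int_{-1}^1F_\theta(\Gamma_x(t))\,dt .$$
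Then $\int F_\theta\,dm=1$, and the chain rule gives
\begin{equation}\label{super}
e^{-n\theta}J_n\cdot F_\theta\circ f^n\le F_\theta,\qquad n\ge0 .
\end{equation}
With constants independent of $\theta$, we have
\begin{equation}\label{wbounds}
\int w_\theta\,dm\ge c,\qquad w_\theta\le\frac C{Q_\theta}\sum_{n\ge0}e^{-n\theta}L_n\le C .
\end{equation}
The first bound is Fubini's theorem in finitely many foliated boxes. The last one is where we use $L_n\le CZ_n$.

Define
$$v_\theta=\sup_{n\ge0}\ e^{-n\theta}J_n\cdot w_\theta\circ f^n .$$
Clearly $v_\theta\ge w_\theta$ and $v_\theta\ge e^{-\theta}J_1\cdot v_\theta\circ f$. If $|t|\le1$ and $y=\Gamma_x(t/J_n(x))$, then $J_n(y)\asymp J_n(x)$ by \eqref{cocycle} and \eqref{affine}. So \eqref{super} gives
$$e^{-n\theta}J_n(x)\,w_\theta(f^nx)\le C\int_{-1}^1F_\theta\bigl(\Gamma_x(t/J_n(x))\bigr)\,dt .$$
The right side is at most a constant times the average of $F_\theta$ over an unstable arc through $x$ of bounded length. Apply the Hardy--Littlewood maximal inequality on the plaques of finitely many foliated boxes, chosen so that every such arc lies in a plaque. We get
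$$m\{v_\theta>R\}\le C/R\qquad\text{for all }R>0 .$$
Therefore the functions $v_\theta^{1/3}$ are bounded in $L^2(m)$. By \eqref{wbounds}, their integrals are bounded away from zero.

Let $V$ be a weak limit of $v_\theta^{1/3}$ along a sequence $\theta\downarrow\chi$, and put $\varphi=\log J_1-\chi$. Then
$$V\ge0,\qquad\int V\,dm>0,\qquad V\ge e^{\varphi/3}\,V\circ f .$$
The set $\{V>0\}$ contains its preimage up to a null set, so it has full measure by ergodicity. Put $u=3\log V$ and $g=u-u\circ f-\varphi$. Then $g\ge0$. Since $\int\varphi\,dm=0$, the averages
$$\frac1n\sum_{i<n}g\circ f^i=\frac{u-u\circ f^n}n-\frac1n\sum_{i<n}\varphi\circ f^i$$
tend to zero in measure. By the ergodic theorem for nonnegative functions, they tend almost everywhere to $\int g\,dm$. Hence $g=0$ almost everywhere. \qed

\subsection{Proof of Proposition \ref{solv}}

Write $H=H^u$, with the sign chosen so that $H$ increases along $e^u$. We have $H\circ\tilde f=aH$, where $a=a_u$ in case (N) and $a=1$ in case (S). On $\wt M$ define
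$$w(x)=H(\Gamma_x(1))-H(x)>0,\qquad D_n(x)=\frac{a^nw(x)}{w(\tilde f^nx)} .$$
A deck transformation multiplies $w$ and all increments of $H$ by the same constant. Hence $w$ varies by a bounded factor on sets of bounded diameter, and the increment of $H$ over a unit unstable arc through $x$ is comparable to $w(x)$. Also, $D_n$ descends to a continuous multiplicative cocycle over $f$.

We claim that $D_n(x)\asymp D_n(y)$ for all $x,y,n$. In case (N) this is clear, since $w\asymp1$.

In case (S), the torus $T$ is transverse to the oriented center foliation, which has a dense leaf. So $T$ does not separate $M$, and it is dual to $\pm k$. Its lifts $T_j$ to the cyclic cover $\wt M/\ker k$ cut that cover into compact pieces $M_j$, $j\in\Z$, with $\partial M_j=T_j\cup T_{j+1}$. With a suitable numbering, $w\asymp b^j$ on $M_j$.

The map $\hat f$ induced by $\tilde f$ on this cover commutes with the deck group. The tori $T$ and $f^nT$ are accessibility classes, so they are equal or disjoint. Hence $\hat f^nT_0\subset M_j$ for some $j$, and then $\hat f^nT_1\subset M_{j+1}$. The compact set $\hat f^nM_0$ bounded by these two tori lies in $M_j\cup M_{j+1}$. So $D_n\asymp b^{-j}$ on $M_0$, and the claim follows.

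Taking logarithms and integrating in $y$, we get $D_n\asymp e^{n\chi_0}$, where $\chi_0=\int\log D_1\,dm$. Let $I$ be a unit unstable arc through $x$ and let $n\ge0$. The increment of $H$ over $\tilde f^nI$ is comparable to $a^nw(x)$. Along this curve, $w\asymp a^nw(x)e^{-n\chi_0}$. Thus $|f^nI|\asymp e^{n\chi_0}$ and $\chi_0=\chi$. This proves (1).

For (2), consider
$$R(x,t)=\frac{H(\Gamma_x(t))-H(x)}{w(x)},$$
which is a continuous function on $M\times\R$. Monotone functions are differentiable almost everywhere, and $\F^u$ is absolutely continuous. So $\rho(x)=\partial_tR(x,0)$ exists and is finite for $m$-almost every $x$. By \eqref{affine},
$$\rho_n(x):=\frac{J_n(x)}{D_n(x)}=J_n(x)\,R\bigl(x,1/J_n(x)\bigr)\longrightarrow\rho(x).$$
By \eqref{ZL} and (1), $\int\rho_n\,dm\le C$. By hypothesis, $\int\log\rho_n\,dm=n(\Lambda^u-\chi)=0$. Hence
$$\int\log^-\rho_n\,dm=\int\log^+\rho_n\,dm\le C,$$
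and Fatou's lemma shows that $\rho>0$ almost everywhere.

We now magnify at a point of differentiability, in the manner of Shub and Sullivan \cite{SS}. If $0<\rho(x)<\infty$, then
$$R(f^nx,t)=\frac{R(x,t/J_n(x))}{R(x,1/J_n(x))}\longrightarrow t .$$
If $x$ is also recurrent, it follows that $R(x,t)=t$. Such points are dense, so $R(x,t)=t$ everywhere. Thus $H\circ\Gamma_x$ is affine and $J_n=D_n\asymp e^{n\chi}$. Finally, $H$ has the continuous positive derivative $w$ along $e^u$ and is constant on center-stable leaves. So it is a $C^1$ submersion. \qed

\section{U.B.D. Property and Rigidity on Solvable Manifolds}

In Theorems \ref{B} and \ref{C}, the equivalence of (a) and (b) follows from Theorem \ref{A} and Proposition \ref{solv}(1). Every model $g$ listed in (c) satisfies $\|Dg^{\pm n}\|\asymp e^{n\chi_\pm}$ for $n\ge0$ and suitable constants $\chi_\pm$. So (c) implies (a), again by Theorem \ref{A}.

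From now on we assume (a) and (b), and we prove (c). This section treats cases (N) and (S). The next lemma is used in case (A) as well.

\begin{lemma}\label{flow}
Let $X^c$ be a continuous $f$-invariant vector field spanning $E^c$, and let $\psi_t$ be its flow along the leaves of $\F^c$. Then $\psi_t$ commutes with $f$ and preserves $\F^s$ and $\F^u$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $t$ be small and let $y$ be close to $x$ in $\F^s(x)$. Inside the center-stable plaque, the local stable leaf of $\psi_tx$ contains a point $\psi_{t'}y$ with $t'$ small. As $n\to\infty$, both $d(f^nx,f^ny)$ and $d(\psi_tf^nx,\psi_{t'}f^ny)$ tend to zero. Hence $d(\psi_tf^ny,\psi_{t'}f^ny)\to0$, which forces $t=t'$. The general case follows by composition, and $\F^u$ is handled using $f^{-1}$.
\end{proof}

By Proposition \ref{solv}(2), applied to $f$ and $f^{-1}$, the map $P$ is a $C^1$ submersion. On $\T^3$ we obtain this using $f^2$, and then return to $f$ itself. The form $dH^s\wedge dH^u$ descends to $M$. Regard $m$ as a volume form and define $X^c$ by
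$$i_{X^c}m=dH^s\wedge dH^u .$$
This continuous vector field spans $E^c$, and $Df\,X^c=\pm(\det\bar f)^{-1}X^c\circ f$.

\subsection{Hyperbolic linearization}

Suppose that $|\det\bar f|\ne1$. This happens exactly when the model is a hyperbolic automorphism $A$ of $\T^3$. Then $f$ is Anosov, and $J^\sigma f^n\asymp e^{n\lambda^\sigma(A)}$ for $\sigma=s,c,u$. In particular $f^2$ and $A^2$ are absolutely partially hyperbolic and have the same periodic data.

By Gogolev--Guysinsky \cite[Theorem 2]{GG}, a conjugacy homotopic to the identity between two such Anosov maps is $C^1$. This applies to the Franks--Manning conjugacy between $f$ and $A$. If $f$ is $C^\infty$, we use the theorem of Saghin and Yang \cite{SY}: a $C^\infty$ conservative partially hyperbolic Anosov diffeomorphism of $\T^3$ with the Lyapunov exponents of its linearization is $C^\infty$ conjugate to it.

\subsection{Compact center leaves}

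In the remaining cases $Df\,X^c=\pm X^c\circ f$. Let $\psi_t$ be the flow of Lemma \ref{flow}, applied to $f^2$. If $f$ is $C^\infty$, the center-stable leaves are uniformly $C^\infty$ by \S\ref{reg}. The function $H^u$ is constant on them and affine on unstable leaves, so it is $C^\infty$ by Journ\'e's theorem. The same is true of $H^s$, and hence of $X^c$ and $\psi$.

Consider case (N) with $|\det\bar f|=1$. The translations $\bar\gamma$ form a lattice. So $P$ descends to a $C^1$ fibration $p:M\to\T^2$ whose fibers are the center circles, and $p\circ f=B\circ p$ for a hyperbolic automorphism $B$.

The map $\psi_t$ preserves $p$, $\F^s$ and $\F^u$, and $p$ is an immersion on each stable and unstable leaf. Hence $\psi_t$ has derivatives along $\F^s$ and $\F^u$ which are continuous in $(t,x)$. The same holds along $\F^c$, so $\psi$ is a $C^1$ flow.

The period of the fiber $p^{-1}(z)$ is a continuous $B$-invariant function of $z$, so it is constant. After rescaling time, $\psi$ is a free action of $\T$ with $f\circ\psi_t=\psi_{\pm t}\circ f$. This gives model (ii) for $f^2$.

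If $M=\T^3$, the circle bundle is trivial. Choose a section $\zeta$ of class $C^1$, or $C^\infty$ if $f$ is $C^\infty$. The diffeomorphism $(z,t)\mapsto\psi_t(\zeta(z))$ conjugates $f$ to a map $(z,t)\mapsto(Bz,\pm t+\tau(z))$. This completes the proof of Theorem \ref{C}.

\subsection{Suspensions}

Consider case (S), with $f$ of class $C^\infty$. By Lemma \ref{flow}, each $\psi_t(T)$ is an accessibility class, so it is equal to $T$ or disjoint from it. A dense center leaf returns to $T$, so there is a least $t_0>0$ with $\psi_{t_0}(T)=T$. The set $\bigcup_t\psi_t(T)$ is open and compact. Hence $T$ is a global section with constant return time $t_0$.

A connected lift $\wt T$ of $T$ meets each fiber of $P$ exactly once, and transversally. The inverse $\zeta:\R^2\to\wt T$ of $P|\wt T$ sends horizontal and vertical lines to stable and unstable leaves. It is locally uniformly $C^\infty$ along these lines, so it is $C^\infty$ by Journ\'e's theorem.

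Use the smooth coordinates $(z,t)\mapsto\tilde\psi_t(\zeta(z))$ on $\wt M$. The deck transformations and $\tilde f$ commute with $\tilde\psi$ and permute the planes $\{t={\rm const}\}$. Therefore
$$\gamma(z,t)=(\bar\gamma z,\ t\pm k(\gamma)t_0),\qquad\tilde f(z,t)=(z,t+\tau)$$
for a constant $\tau\ne0$. So $f$ is the time-$\tau$ map of an algebraic suspension flow, which is model (iii).

\section{Rigidity in the Accessible Case}

It remains to prove Theorem \ref{B}(c) in case (A). We construct a center flow and show that it is a smooth Anosov flow. The use of Journ\'e's theorem follows Avila, Viana and Wilkinson \cite{AVW}; see \cite{BZ} for a topological classification of maps with neutral center.

By \eqref{cont} for $f$ and $f^{-1}$, there are continuous vector fields $X^u,X^s$ spanning $E^u,E^s$ such that
$$Df\,X^u=e^{\chi^u}X^u\circ f,\qquad Df\,X^s=e^{-\chi^s}X^s\circ f .$$
Choose $X^c$ in $E^c$ with $m(X^s,X^c,X^u)=1$. Then $Df\,X^c=e^{\chi^s-\chi^u}X^c\circ f$. If $\chi^s\ne\chi^u$, then $f$ is Anosov and $M$ is a torus \cite{N}, which is excluded in case (A). So $\chi^s=\chi^u=:\chi$ and $X^c$ is invariant.

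Let $\psi_t$ be the flow of Lemma \ref{flow}, and let $h^u_r,h^s_r$ be the flows of $X^u,X^s$. Both $r\mapsto h^u_r(x)$ and $r\mapsto\Gamma_x(\|X^u(x)\|r)$ conjugate $f$ to multiplication by $e^\chi$, and they have the same derivative at $0$. Iterating backwards shows that they coincide. So the orbits of $h^u$ are uniformly $C^\infty$ parametrized curves, and the same holds for $h^s$.

\begin{lemma}\label{comm}
There is $\kappa\ne0$ such that
$$\psi_t\circ h^u_r=h^u_{e^{\kappa t}r}\circ\psi_t,\qquad\psi_t\circ h^s_r=h^s_{e^{-\kappa t}r}\circ\psi_t .$$
Moreover, each $\psi_t$ is $C^1$ and preserves $m$.
\end{lemma}

\begin{proof}
Fix $t$. By Lemma \ref{flow}, $\psi_th^u_rx=h^u_{\xi(x,r)}\psi_tx$, where $\xi$ is continuous and increasing in $r$. Since $\psi_t$ commutes with $f$,
$$\xi(f^nx,r)=e^{n\chi}\xi(x,e^{-n\chi}r).$$
Almost every $x$ is recurrent and has a finite derivative $\partial_r\xi(x,0)$. At such a point the last identity shows that $\xi(x,\cdot)$ is linear. By continuity, $\xi(x,r)=\xi(x,1)r$ for all $x$. The function $\xi(\cdot,1)$ is continuous and $f$-invariant, hence constant. This constant is continuous and multiplicative in $t$, so it equals $e^{\kappa t}$ for some $\kappa$.

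In the same way we get a factor $e^{\kappa't}$ for $h^s$. Then $\psi_t$ is $C^1$ by \S\ref{reg}, and it has constant Jacobian $e^{(\kappa+\kappa')t}$. So $\kappa'=-\kappa$ and $\psi_t$ preserves $m$.

Suppose that $\kappa=0$. The map $(t,r)\mapsto\psi_th^u_rx$ is then a $C^1$ immersion with partial derivatives $X^c$ and $X^u$. Let $\beta$ be as in Proposition \ref{form}. The integral of $d\beta$ over the square $[0,R]^2$ has modulus at least $cR^2$. The integral of $\beta$ over its boundary has modulus at most $CR$. For large $R$ this contradicts Stokes' theorem.
\end{proof}

\begin{lemma}
The vector field $X^c$ is $C^\infty$.
\end{lemma}

\begin{proof}
On a small center-unstable plaque through $x$, define $q(\psi_th^u_rx)=r$. This function is constant along center leaves. By Lemma \ref{comm}, it is a nonconstant affine function of time along the orbits of $h^u$. By Journ\'e's theorem it is a $C^\infty$ submersion, with bounds independent of $x$. Thus $\F^c$ is a uniformly $C^\infty$ foliation inside the center-unstable leaves. The same holds inside the center-stable leaves.

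Consider the local projection along $\F^c$ onto a smooth transverse disc. By the above, it is uniformly $C^\infty$ along $\F^{cu}$ and along $\F^s$. By Journ\'e's theorem it is $C^\infty$, and it is a submersion. So $E^c$ is a $C^\infty$ bundle, and the function
$$\log J^cf=\log\|X^c\|\circ f-\log\|X^c\|$$
is $C^\infty$. By Theorem \ref{W}(3), so is $\log\|X^c\|$.
\end{proof}

Therefore $\psi$ is a $C^\infty$ conservative Anosov flow, and its positive Lyapunov exponent equals $|\kappa|$ at every point. By Ruelle's inequality and Pesin's formula, $m$ is its measure of maximal entropy.

By \cite[Theorem A]{DLVY}, a $C^k$ Anosov flow on a closed $3$-manifold, $k\ge5$, whose measure of maximal entropy is a smooth volume is $C^{k-\varepsilon}$ conjugate to an algebraic flow, up to a constant rescaling of time. A $C^1$ conjugacy between transitive $C^\infty$ Anosov flows in dimension three is $C^\infty$ \cite{dL}. So $\psi$ is $C^\infty$ conjugate to a rescaled algebraic flow.

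Finally, let $g=f\circ\psi_{-\chi/\kappa}$. It preserves $X^s$, $X^c$ and $X^u$, so it is an isometry of a continuous Riemannian metric. Hence there are $n\ge1$ for which $g^n$ is arbitrarily $C^0$ close to the identity. Let $x$ have a dense $\psi$-orbit. Since $g^n$ commutes with $\psi$, the orbits of $x$ and $g^nx$ stay close for all time. By expansivity, $g^nx=\psi_ax$ for some $a$, and then $g^n=\psi_a$ by density. As $g^n$ preserves $X^u$ and $\kappa\ne0$, we have $a=0$. Thus
$$f^n=\psi_{n\chi/\kappa}.$$
This is model (iii), and Theorem \ref{B} is proved. \qed

\section{Appendix}

We prove Proposition \ref{form}, starting from Sullivan's duality between forms and foliation cycles \cite{Su}. We assume that no such $\beta$ exists and show that $\pi_1(M)$ is nilpotent.

The functions $d\beta(e^c,e^u)$ form a linear subspace of $C^0(M)$ that misses the open cone of positive functions. By the Hahn--Banach theorem, there is a nonzero finite positive measure $\mu$ such that
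\begin{equation}\label{cycle}
\int d\beta(e^c,e^u)\,d\mu=0
\end{equation}
for all smooth $1$-forms $\beta$, and hence for all $C^1$ ones. Applying this to $(f^n)^*\beta$, we see that $f^n_*(J^cf^n\,J^uf^n\,\mu)$ also satisfies \eqref{cycle}. Sum these measures over $n\in\Z$ with small positive weights. We may thus assume that the support $S$ of $\mu$ is $f$-invariant.

Let $\omega$ be the continuous $1$-form such that $\omega\wedge\alpha=\alpha(e^c,e^u)\,m$ for all $2$-forms $\alpha$. Its kernel is $E^{cu}$, and we orient $M$ so that $\omega(e^s)>0$. Identify $\mu$ with a generalized function by means of $m$. Then \eqref{cycle} says that $\eta=\mu\,\omega$, a $1$-form with measure coefficients, is closed.

\begin{lemma}
$S=M$.
\end{lemma}

\begin{proof}
We first show that $W=\bigcup_{x\in S}\F^s_1(x)$ is a neighborhood of $S$. Take $x\in S$ and a convex chart around $x$ in which $e^s(x)=\partial_3$ and $E^{cu}(x)=\{v_3=0\}$. Shrink the chart so that, at each of its points, $\omega$ is positive on the cone
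$$\mathcal C=\{v:v_3>|(v_1,v_2)|\}.$$
In this chart $\eta=dG$ for a distribution $G$. The mollifications $G_\epsilon$ of $G$ are nondecreasing in every direction of $\mathcal C$.

Fix a small $\delta>0$, and let $y_-,y_+$ denote the endpoints of $\F^s_\delta(y)$. There is a neighborhood $U$ of $x$ such that $y_+-z$ and $z-y_-$ lie in $\mathcal C$ for all $y,z\in U$. Then
$$G_\epsilon(y_-)\le G_\epsilon(z)\le G_\epsilon(y_+).$$
Suppose that $\F^s_\delta(y)$ misses $S$ for some $y\in U$. Then $G$ is constant near this arc, so $G_\epsilon(y_-)=G_\epsilon(y_+)$ for small $\epsilon$. It follows that $G$ is constant on $U$, contrary to $x\in S$. Hence $U\subset W$.

The sets $f^n(W)$, $n\ge0$, decrease to $S$ and all have the same volume. So $m(W\setminus S)=0$, and the open set ${\rm int}(W)\setminus S$ is empty. Thus $S$ is open and closed.
\end{proof}

We now smooth $\eta$. Choose smooth vector fields $Y_1,\dots,Y_N$ that span every tangent space. For $a\in\R^N$, let $g_a$ be the composition of their time-$a_i$ maps. Let $\vartheta\ge0$ be a smooth function on $\R^N$, supported near $0$, with $\vartheta(0)>0$. Since $a\mapsto g_a(x)$ is a submersion near $0$, the form
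$$\eta'=\int g_a^*\eta\ \vartheta(a)\,da$$
is smooth, and it is closed. For small $a$ we have $(g_a^*\omega)(e^s)\ge c$. So $\eta'(e^s)$ is at least $c$ times the smooth function $\int g_a^*\mu\ \vartheta(a)\,da$. This function is positive everywhere, because $\mu$ has full support. Hence $\eta'(e^s)>0$ on $M$.

By Tischler's argument \cite{T}, approximating $\eta'$ by a closed form with rational periods gives a fibration of $M$ over the circle, with connected fibers transverse to $E^s$. The tangent bundle of a fiber is isomorphic to the restriction of $TM/E^s$, which is trivial. So $M$ is a torus bundle with monodromy in $SL(2,\Z)$.

Let $I$ be a stable arc oriented by $e^s$. Then $\int_{f^{-2n}I}\eta'\ge c|f^{-2n}I|$ grows exponentially. If the first Betti number of $M$ were $1$, then $f^2$ would act trivially on $H^1(M;\R)$. We would have $(f^{-2})^*\eta'=\eta'+dq$ for some function $q$, and these integrals would be $O(n)$. So the first Betti number is at least $2$. The monodromy therefore has eigenvalue $1$ and is unipotent, and $\pi_1(M)$ is nilpotent. \qed

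\end{document}
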